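\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}

\begin{document}

\title{\bf Counting walks in an octant: a complete criterion for holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract.}
We determine all non-singular weighted models of small-step walks in the octant whose generating function, marking both endpoints and the length, is holonomic. The group must be finite, and the model must either have the geometry of a Weyl chamber or split as a Hadamard product. In particular, this function is non-holonomic for all 170 finite group models left open by Bacher, Kauers and Yatchak. For 132 of them we prove non-holonomy from every fixed starting point. In any dimension, and for steps of any size, we show that holonomy forces the cone to be a product of Weyl chambers and planar wedges.}

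\section{Introduction}

Let $\mathcal S\subset\mathbb Z^d$ be a finite set of steps with weights $w(s)>0$, and let $S(x)=\sum_s w(s)x^s$. We write $e(p,q;n)$ for the total weight of the paths of length $n$ from $p$ to $q$ which stay in the orthant $\{1,2,\ldots\}^d$, and we set
\[
Q_p(x;t)=\sum_{q,n}e(p,q;n)x^qt^n,\qquad F(\zeta,x;t)=\sum_p\zeta^pQ_p(x;t).
\]
A function is \emph{holonomic}, or D-finite, if it satisfies in each variable a linear differential equation with polynomial coefficients. The classification problem asks which models have holonomic generating functions.

All our models are \emph{non-singular}: $\mathcal S$ lies in no half-space $\{s:\langle v,s\rangle\geq0\}$ with $v\neq0$. Then $S$ has a unique critical point in $]0,\infty[^d$. After rescaling the variables, which does not affect holonomy, this point is $(1,\ldots,1)$ and $w$ is a centered probability. Let $(c_{ij})$ be its covariance matrix. A linear map that makes the covariance the identity sends the orthant to a cone $\mathscr C$ with dihedral angles
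\[
\alpha_{ij}=\arccos\bigl(-c_{ij}/\sqrt{c_{ii}c_{jj}}\bigr).
\]
If the steps are \emph{small}, \textit{i.e.}, $\mathcal S\subset\{-1,0,1\}^d$, we write $S=A_ix_i+B_i+C_i/x_i$ with $A_i,B_i,C_i$ free of $x_i$, and $R_i=C_i/A_i$. The \emph{group of the walk} $G$ is generated by the involutions $\varphi_i:x_i\mapsto R_i/x_i$. It leaves $S$ invariant.

For small steps in the quadrant, holonomy is equivalent to the finiteness of $G$. This was conjectured, and partly proved, by Bousquet-M\'elou and Mishna \cite{BMM}. Building on \cite{FIM}, Raschel \cite{R} gave integral formulas for the non-singular unweighted models, and showed that their integrands are algebraic exactly when $G$ is finite. The equivalence was completed in \cite{BK,KR,BRS}, and extended to arbitrary weights in \cite{DER}.

In the octant no such criterion has been available. The systematic studies \cite{BBKM,BKY} find holonomic models by two methods, orbit sums (see also \cite{Y}) and Hadamard decompositions. They leave $170$ unweighted models with a finite group to which neither method applies. Of these, $132$ have a group of order $12$, and $38$ a group of order $24$ or $48$. The finite groups that can occur are studied in \cite{GHR,EHR}.

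The usual way to exclude holonomy is to prove that a critical exponent is irrational \cite{BRS}. By \cite{DW}, this exponent comes from the first Dirichlet eigenvalue of the spherical triangle with angles $\alpha_{ij}$. Apart from special triangles, its arithmetic nature is unknown \cite{BPRT,DS}. For the $132$ models the exponent is rational, so it gives no information. The use of the next eigenvalue was proposed in \cite{HJR}. We shall use the whole spectrum, and we shall need no irrationality statement.

\section{Main results}

In dimension three we write $(x,y,z)$ for $(x_1,x_2,x_3)$.

\begin{defn}
A small-step model in the octant is
\begin{itemize}
\item[---] \emph{Weyl} if its three angles are of the form $\pi/m$, with $m$ an integer;
\item[---] \emph{Hadamard} if, up to a permutation of the coordinates, $S=U(x,y)+V(x,y)T(z)$ or $S=U(z)+V(z)T(x,y)$ for some Laurent polynomials $U,V,T$;
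\item[---] of \emph{Kreweras type} if, up to a permutation of the coordinates,
\begin{equation}\label{Kr}
S=a(z)\Bigl(xy+\frac1x+\frac1y\Bigr)+b(z)\Bigl(x+y+\frac1{xy}\Bigr)+c(z).
\end{equation}
\end{itemize}
\end{defn}

\begin{thm}\label{main}
For a non-singular weighted model with small steps in the octant, $F$ is holonomic if and only if $G$ is finite and the model is Weyl or Hadamard.
\end{thm}

Thus the two known methods account for all holonomic cases. In the plane, Kreweras' and Gessel's walks are holonomic although their angle is obtuse. In the octant this happens only through a planar Hadamard factor. The $170$ models of \cite{BKY} are not Hadamard and each has an obtuse angle, so $F$ is non-holonomic for all of them. For most of them we can also fix the starting point.

\begin{thm}\label{fixed}
If a non-singular model of Kreweras type is not Hadamard, then $Q_p$ is non-holonomic for every starting point $p$.
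\end{thm}

An unweighted model \eqref{Kr} with $A_3\neq C_3$, both non-zero, can be chosen in $7\cdot6\cdot4=168$ ways. It is Hadamard when $a=0$, $b=0$ or $a=b$, and each case occurs $12$ times. The other $132$ models have a group of order $12$ and a zero orbit sum. They are the $132$ models of \cite[Table 1]{BKY}.

The geometric part of Theorem \ref{main} holds in much greater generality.

\begin{thm}\label{cone}
Consider a non-singular weighted model in dimension $d\geq3$, with steps of any size. If $F$ is holonomic, then $\mathscr C$ is an orthogonal product of chambers of finite reflection groups and of planar wedges with angles in $\pi\mathbb Q$.
\end{thm}

\begin{rem}\label{limit}{\rm
If $F$ is holonomic then so is every $Q_p$. For small steps in the quadrant the converse is true, by \cite{DER} and Lemma \ref{planar} below. In the octant we do not prove the converse in general. Outside Theorem \ref{fixed}, our negative results concern $F$ and not an individual $Q_p$.}
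\end{rem}

\section{Approach via scaling limits and monodromy}

\subsection{Structure of the remainder of the paper}

\textit{Step 1.} Holonomy passes from the walk to Brownian motion in $\mathscr C$, and then to the generating series of the spectrum of the spherical triangle. This series has integer coefficients, and is therefore essentially rational (Section \ref{scaling}).

\medskip
\textit{Step 2.} We compute one of its poles from local geometry, and we find the sign of the same pole from billiard trajectories. The two results are compatible only if the triangle is Weyl or has two right angles. This gives Theorem \ref{cone} (Section \ref{triangles}).

\medskip
\textit{Step 3.} With two right angles, the only models which are neither Weyl nor Hadamard are of Kreweras type (Lemma \ref{bi}). For these we solve a boundary value problem and obtain infinitely many independent branches. This gives Theorem \ref{fixed} (Section \ref{krew}).

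\medskip
\textit{Step 4.} We prove that the remaining models are holonomic (Section \ref{positive}).

\medskip
We use the standard closure properties \cite{L}. Holonomy is preserved by sums, products, well-defined algebraic substitutions, sections, diagonals, Hadamard products and positive parts. The integral of an algebraic function over a fixed cycle is holonomic in the parameters.

\subsection{Marginals and the group}

\begin{lem}\label{marg}
If $F$ is holonomic, then so is the function $F$ of the model $S(x_1,\ldots,x_{d-1},c)$, for any $c>0$.
\end{lem}

\begin{proof}
Let the integer $m$ bound the size of the steps. A path of length $n$ starting at height $p_d=mn+1$ cannot reach the last wall. So the new counts are the sums $\sum_{q_d}e(p,q;n)c^{q_d-p_d}$ at $p_d=mn+1$. They are obtained from $F$ by a substitution and a diagonal.
\end{proof}

\begin{lem}\label{order}
If $\varphi_i\varphi_j$ has finite order, this order is that of the rotation by $2\alpha_{ij}$.
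\end{lem}

\begin{proof}
We argue as in \cite{GHR,EHR}. The map $\varphi_i$ fixes $(1,\ldots,1)$. Its differential there is the reflection of the $i$th basis vector, orthogonal for the form $(c_{ij})$. A map of finite order with trivial differential at a fixed point is the identity.
\end{proof}

If $\varphi_i$ and $\varphi_j$ commute, then $R_i\circ\varphi_j=R_i$ and $R_j\circ\varphi_i=R_j$. The first identity shows that
\begin{equation}\label{dep}
\text{if $R_i$ depends on $x_j$ and $R_j$ depends on $x_k$, then $R_i$ depends on $x_k$.}
\end{equation}
Taking $k=i$, we see that $R_i$ is free of $x_j$ or $R_j$ is free of $x_i$.

\begin{lem}\label{bi}
Let $G$ be finite and $\alpha_{13}=\alpha_{23}=\pi/2$. If the model is not Hadamard, then either it has the form \eqref{Kr} and $\alpha_{12}=2\pi/3$, or $R_1=y$, $R_2=x$ and $\alpha_{12}=\pi/3$.
\end{lem}

\begin{proof}
By Lemma \ref{order}, $\varphi_3$ commutes with $\varphi_1$ and $\varphi_2$. No $R_i$ is constant, since the model is not Hadamard. Say that $R_3$ depends on $x$. By \eqref{dep} we get in turn that $R_1=R_1(y)$, that $R_3$ depends on $y$, and that $R_2=R_2(x)$. Hence $A_3,B_3,C_3$ are invariant under $\varphi_1$ and $\varphi_2$.

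Let $\mathcal I$ be the space of invariant Laurent polynomials in $x,y$ with exponents in $\{-1,0,1\}^2\setminus\{0\}$. As the model is not Hadamard, $\dim\mathcal I\geq2$. Write $R_1=N/D$ in lowest terms. The coefficients of $x$ and $1/x$ in $P\in\mathcal I$ are $D\ell/y$ and $N\ell/y$, where $\ell(y)$ is a polynomial of degree at most $2-\deg R_1$. If $\ell=0$, then $P$ is a function of $y$ invariant under $\varphi_2$, so $P=0$. Thus $\deg R_1=1$, and the two coefficients of $\ell$ are coordinates on $\mathcal I$. The same holds for $R_2$.

Consider the coefficients of $xy$ and $x/y$ as linear forms on $\mathcal I$. The description by $R_2$ shows that they are proportional. The description by $R_1$ shows that they are independent unless $D$ is a monomial. So $D$ is a monomial, and likewise $N$. Therefore $R_1=y^{\pm1}$ and $R_2=x^{\pm1}$. The signs agree, because each one determines which corners of the square occur in $\mathcal I$. The sign $-$ gives \eqref{Kr}. In both cases the angle follows from the invariance of the covariance.
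\end{proof}

\subsection{Proof of Theorem \ref{main}}

Sufficiency is proved in Section \ref{positive}. Assume that $F$ is holonomic. By Theorem \ref{cone}, the model is Weyl or has two right angles.

We use \cite[Theorem 1]{DER}: a non-singular weighted small-step model in the quadrant with $Q_{(1,1)}$ holonomic has a finite group. With Lemma \ref{marg}, this shows that $\varphi_1\varphi_2$ has finite order on every plane $z=c>0$. One order occurs for infinitely many $c$, so $\varphi_1\varphi_2$ has finite order $m_{12}$. The other two pairs are treated in the same way. By Lemma \ref{order} we have $1/m_{12}+1/m_{13}+1/m_{23}>1$; in the Weyl case this is because the angles of a spherical triangle sum to more than $\pi$. So $G$ is a quotient of a finite Coxeter group.

If the model were neither Weyl nor Hadamard, it would be of Kreweras type by Lemma \ref{bi}. This contradicts Theorem \ref{fixed}.\hfill$\square$

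\section{Holonomy in the scaling limit}\label{scaling}

Here $d=3$ and the steps are arbitrary. Let $\mathscr T$ be the triangle cut out by $\mathscr C$ on the unit sphere. We write its Dirichlet eigenvalues, with multiplicity, as $\mu_j^2-1/4$ with $\mu_j>0$, and we put
\[
Z(s)=\sum_je^{-s\mu_j},\qquad\operatorname{Re}s>0.
\]

\begin{prop}\label{mero}
If $F$ is holonomic, then the $\mu_j$ lie in finitely many classes modulo $1$, and $Z$ is meromorphic on $\mathbb C$.
\end{prop}

For a power series or a distribution $f$ in $N$ variables, let $d_k(f)$ be the dimension of the span of the $x^\beta\partial^\gamma f$ with $|\beta|+|\gamma|\leq k$. Following Bernstein \cite{Ber}, we call a distribution holonomic if $d_k(f)=O(k^N)$. A holonomic power series obeys the same bound. Indeed, express its derivatives in a finite basis over the rational functions; the coordinates have a common denominator and numerators of degree $O(k)$.

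Linear independence is an open condition, so
\begin{equation}\label{lsc}
f_\eps\to f\text{ as distributions}\quad\Longrightarrow\quad d_k(f)\leq\liminf d_k(f_\eps).
\end{equation}

\begin{lem}\label{ops}
Holonomic distributions are stable under tensor products and polynomial automorphisms of $\mathbb R^N$. Let $f(x,y)$ be holonomic. If $f(x,\eps y)\to g(x)$ in $L^1_{\rm loc}$, then $g$ is holonomic. If $f$ is integrable, then $\int f\,{\rm d}y$ is holonomic.
\end{lem}

\begin{proof}
We have $d_k(f\otimes g)\leq d_k(f)d_k(g)\leq d_{2k}(f\otimes g)$, and an automorphism multiplies the degrees of operators by a bounded factor. Dilations preserve $d_k$. Let $y$ have $N'$ coordinates, and apply \eqref{lsc} to $f(x,\eps y)\to g\otimes1$ and to $\eps^{-N'}f(x,y/\eps)\to(\int f\,{\rm d}y)\otimes\delta_0$. We conclude since $d_k(1)=d_k(\delta_0)=\binom{k+N'}{N'}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mero}]
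By Donsker's theorem, the measures
\[
f_\eps=\eps^5\sum_{p,q,n}e(p,q;n)\,\delta_{(\eps p,\eps q,\eps^2n)}
\]
converge to the transition density of the limiting Brownian motion killed on leaving the octant, extended by zero. Multiplying $e$ by an index, or taking a backward difference, acts on $F$ by an operator of degree at most $2$. The rescaled differences of $f_\eps$ converge to the derivatives of the limit. As in \eqref{lsc}, the limit satisfies $d_k\leq d_{2k}(F)$. After a linear change of variables, the Dirichlet heat kernel $K_t(x,y)$ of $\mathscr C$ is thus a holonomic distribution.

Apply Lemma \ref{ops} to $K_{1+t}(x,y+\lambda x)(1-\lambda)^3\mathbf 1_{]0,1[}(\lambda)$. First restrict to $y=0$, $t=0$, which is allowed since $K$ is continuous at positive times. Then integrate in $x$, which is allowed by the Gaussian bound on $K$. It follows that $\int K_1(x,\lambda x)\,{\rm d}x$ satisfies on $]0,1[$ a linear differential equation with polynomial coefficients.

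Let $m_j$ be the normalized eigenfunctions of $\mathscr T$. We have \cite[Lemma 1]{BS}
\[
K_1(r\theta,r'\theta')=(rr')^{-1/2}e^{-(r^2+r'^2)/2}\sum_jI_{\mu_j}(rr')m_j(\theta)m_j(\theta').
\]
Since $\int_0^\infty e^{-(1+\lambda^2)v}I_\mu(2\lambda v)\,{\rm d}v=\lambda^\mu/(1-\lambda^2)$, we obtain (compare \cite{Bal})
\[
(1-\lambda^2)\int_{\mathscr C}K_1(x,\lambda x)\,{\rm d}x=\sum_j\lambda^{\mu_j-1/2}.
\]
So the right-hand side is annihilated by an operator $\sum_{i\geq0}\lambda^iP_i(\lambda\partial_\lambda)$, with $P_0\neq0$. The terms whose exponents lie in a given class modulo $1$ form a solution by themselves, and their least exponent is a root of $P_0$. Hence there are finitely many classes.

Each class contributes a power of $\lambda$ times a holonomic series with integer coefficients, convergent in the unit disc. By the P\'olya--Carlson theorem \cite{Car}, such a series is rational or has the unit circle as natural boundary. Holonomy excludes the second case. It remains to put $\lambda=e^{-s}$.
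\end{proof}

\section{Spherical triangles}\label{triangles}

\begin{prop}\label{rigid}
Let $\mathscr T$ be a spherical triangle with angles $\alpha_1,\alpha_2,\alpha_3\in\,]0,\pi[$. If $Z$ is meromorphic on $\mathbb C$, then all the $\pi/\alpha_i$ are integers, or two of the angles are right.
\end{prop}

We write $\Lambda=(-\Delta+1/4)^{1/2}$, with Dirichlet conditions. The first lemma compares $\mathscr T$ with lunes, as Watson \cite{W} did for the heat trace; see also \cite{U}.

\begin{lem}\label{fe}
If $Z$ is meromorphic on $\mathbb C$, then
\begin{equation}\label{FE}
Z(s)+Z(-s)=\frac{\sum_{i=1}^3\coth\bigl(\pi s/(2\alpha_i)\bigr)-\coth(s/2)}{4\sinh(s/2)}.
\end{equation}
\end{lem}

\begin{proof}
Let $\Omega$ be $\mathscr T$, a lune of angle $\alpha_i$, a hemisphere or the sphere. Let $\psi$ be smooth, even and supported in $]-\delta,\delta[$, and let $\widehat\psi(\Lambda)=\int\psi(t)\cos(t\Lambda)\,{\rm d}t$. By finite propagation speed, the kernel of $\widehat\psi(\Lambda)$ at $(x,x)$ depends only on the $\delta$-neighborhood of $x$ in $\Omega$.

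Cut off each corner along the perpendiculars to its sides at a small fixed distance from the vertex, and take $\delta$ much smaller than this distance. The contribution of a corner to the trace depends only on its angle. Outside the corners, the kernel is the same function of the distance to the boundary as in the hemisphere. Hence
\[
\operatorname{Tr}\widehat\psi(\Lambda)=\kappa_0\,{\rm area}(\Omega)+\kappa_1\,{\rm length}(\partial\Omega)+\sum_{\rm corners}\kappa(\alpha),
\]
where $\kappa_0,\kappa_1,\kappa$ do not depend on $\Omega$.

The eigenvalue $n+1/2$ of $\Lambda$ has multiplicity $2n+1$ on the sphere and $n$ on the hemisphere. By Poisson summation, $2\pi\kappa_1=-\frac12\sum_{n\geq0}\widehat\psi(n+1/2)=-\frac\pi2\psi(0)$. Take $\psi$ vanishing near $0$, so that $\kappa_1=0$. The area of $\mathscr T$ is $\sum\alpha_i-\pi$. Therefore twice the trace for $\mathscr T$ equals the sum of the traces for the three lunes, minus the trace for the hemisphere.

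On the lune of angle $\alpha\leq\pi$, the eigenvalues of $\Lambda$ are $k\pi/\alpha+n+1/2$, with $k\geq1$ and $n\geq0$. Its function $Z_\alpha$ thus satisfies
\[
Z_\alpha(s)+Z_\alpha(-s)=\frac{\coth(\pi s/(2\alpha))}{2\sinh(s/2)}.
\]
Finally $\operatorname{Tr}\widehat\psi(\Lambda)=\int\psi(t)Z(it)\,{\rm d}t$ when the support of $\psi$ avoids the poles. This gives \eqref{FE} on a segment of the imaginary axis, hence everywhere.
\end{proof}

The second lemma is a one-sided version, for our billiard, of the leading term of a trace formula of Duistermaat--Guillemin type \cite{DG}.

\begin{lem}\label{sign}
For any triangle $\mathscr T$, we have $\limsup_{\eps\downarrow0}\eps^2\operatorname{Re}Z(\eps+2i\pi)\leq0$.
\end{lem}

\begin{proof}
Let $W=-\cos(2\pi\Lambda)$. Using a chart, embed $L^2(\mathscr T)$ isometrically in $L^2(\mathbb R^2)$. Let $\phi=\phi_{x,\xi}$ be the normalized Gaussian wave packet of width $\eps^{1/2}$, position $x$ and frequency $\xi/\eps$. When $x$ is interior to $\mathscr T$, we may cut $\phi$ off near $x$ with an error $O(\eps^\infty)$. We claim that
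\begin{equation}\label{packet}
\liminf_{\eps\downarrow0}\,\langle W\phi,\phi\rangle\geq0\quad\text{for almost every }(x,\xi)\in T^*\mathscr T.
\end{equation}

Let $\Lambda_0$ be the operator $\Lambda$ of the whole sphere, and $v_\pm(t)=e^{\pm it\Lambda_0}\phi$. With all their derivatives, the waves $v_\pm(t)$ are $O(\eps^\infty)$ away from the points $\gamma_\pm(t)$, where $\gamma_\pm$ are the two geodesics leaving $x$ along $\xi$ and $-\xi$. For almost every $(x,\xi)$, the two corresponding billiard trajectories of length $2\pi$ avoid the vertices.

Unfold each trajectory into a chain of reflected triangles. Multiply $v_\pm(t)$ by a cutoff supported in a small ball around $\gamma_\pm(t)$, and fold the result back into $\mathscr T$, with a change of sign at each reflection. The folded waves satisfy the Dirichlet condition, and they solve $(\partial_t^2+\Lambda^2)v=O(\eps^\infty)$. By the energy estimate, their half-sum is $\cos(t\Lambda)\phi+o(1)$ in $L^2$.

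The spectrum of $\Lambda_0$ lies in $\mathbb Z+1/2$, so $v_\pm(2\pi)=-\phi$. Thus
\[
W\phi=\tfrac12\det(g_+)\,\phi\circ g_++\tfrac12\det(g_-)\,\phi\circ g_-+o(1),
\]
where $g_\pm$ belong to the countable group generated by the reflections in the sides. Almost every $x$ is fixed by no $g\neq1$ in this group, and then $\langle\phi\circ g,\phi\rangle\to0$ for $g\neq1$. The terms with $g_\pm=1$ are positive. This proves \eqref{packet}.

We also have $(\eps^2\Lambda^2-|\xi|^2)\phi\to0$, whence $e^{-\eps\Lambda}\phi=e^{-|\xi|}\phi+o(1)$. The operator $(1+W)e^{-\eps\Lambda}$, extended by zero, is non-negative. The resolution of the identity by wave packets and Fatou's lemma give
\[
\liminf_{\eps\downarrow0}\eps^2\operatorname{Tr}\bigl[(1+W)e^{-\eps\Lambda}\bigr]\geq\frac1{4\pi^2}\int_{T^*\mathscr T}e^{-|\xi|}\,{\rm d}x\,{\rm d}\xi=\lim_{\eps\downarrow0}\eps^2Z(\eps).
\]
The last equality is Weyl's law. The trace on the left is $Z(\eps)-\operatorname{Re}Z(\eps+2i\pi)$.
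\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
Since $|Z(\eps+2i\pi)|\leq Z(\eps)=O(\eps^{-2})$, the pole of $Z$ at $2i\pi$ has order at most two. Let $\rho$ be the coefficient of $(s-2i\pi)^{-2}$. The same coefficient in $Z(-s)$ is $\overline\rho$. The function $\coth(\pi s/(2\alpha))$ has a pole at $2i\pi$ exactly when $\pi/\alpha$ is an integer. So \eqref{FE} yields
\[
2\operatorname{Re}\rho=1-\frac1\pi\sum_{i\,:\,\pi/\alpha_i\in\mathbb Z}\alpha_i.
\]
By Lemma \ref{sign}, the last sum is at least $\pi$. Each of its terms is at most $\pi/2$. Hence it has three terms, or two terms equal to $\pi/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cone}]
By Lemma \ref{marg} with $c=1$, Propositions \ref{mero} and \ref{rigid} apply to every triple of coordinates. If $\pi/\alpha_{ij}$ is not an integer, then $\alpha_{ik}=\alpha_{jk}=\pi/2$ for all other $k$, so the wedge of angle $\alpha_{ij}$ is an orthogonal factor of $\mathscr C$. The triangle $(\alpha_{ij},\pi/2,\pi/2)$ has all the numbers $n\pi/\alpha_{ij}+3/2$, $n\geq1$, among its $\mu$'s. Hence $\alpha_{ij}\in\pi\mathbb Q$ by Proposition \ref{mero}. The remaining factor is a simplicial cone whose angles are all of the form $\pi/m$. Such a cone is a chamber of a finite reflection group.
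\end{proof}

\section{Models of Kreweras type: proof of Theorem \ref{fixed}}\label{krew}

Let $S$ be as in \eqref{Kr}, non-singular and not Hadamard. Then $a$ and $b$ are non-zero, hence positive on $]0,\infty[$. Moreover $A_3$ and $C_3$ are linearly independent, and $1$ and $B_3$ do not both lie in their span. We can therefore fix $t\in\,]0,1[$ such that
\begin{equation}\label{indep}
A_3,\quad B_3-1/t,\quad C_3\quad\text{are linearly independent.}
\end{equation}
In this section $w=1/(xy)$. The maps $\varphi_1$ and $\varphi_2$ exchange $w$ with $x$ and with $y$ respectively, and they commute with $\varphi_3$. We have $S=ae_2+be_1+c$, where $e_1,e_2$ are the elementary symmetric functions of $x,y,w$.

\subsection{The survival function}

Let $Q=Q_p(x,y,z;t)+Q_p(y,x,z;t)$. Removing the last step of a path gives
\begin{equation}\label{ker}
(1-tS)Q=\Phi(x,y,z)-L(x,z)-L(y,z),\qquad\Phi=(x^{p_1}y^{p_2}+x^{p_2}y^{p_1})z^{p_3}-M(x,y).
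\end{equation}
Here $M$ counts the paths stopped at their first exit when this exit is on the third wall. The two terms $L$ count the other exits, those on the common edge being shared equally. If $Q_p$ is holonomic, so are $L$ and $M$.

At a positive point where $tS\leq1$, the terms of $tS$ form a sub-probability on the steps, so $L$ and $M$ converge. Let $\Sigma$ be the surface $tS=1$ in $]0,\infty[^3$. Each of the three boundary series omits one variable. It is therefore analytic at the points of $\Sigma$ where the derivative of $S$ in that variable is non-zero. Also, $M$ is holomorphic in a bidisc of radius larger than $1$.

Let $N$ be the right-hand side of \eqref{ker}. On $\Sigma$, it is a positive combination of the probabilities that the walk with law $tS$ never exits, from $p$ and from its mirror image. So $N=0$ unless the drift is positive, \textit{i.e.}, unless $x>w$, $y>w$ and $\partial_zS>0$. In that case $N>0$ by the law of large numbers, since the walk can go arbitrarily far from the walls. Indeed, it can first repeat a step $(i,j,1)$ with $i,j\geq0$, and then a step $(1,1,k)$.

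On the part of $\Sigma$ where $x,y>w$ we define
\[
h=N-N\circ\varphi_3.
\]
The term $M$ cancels, so $h$ is analytic. It is symmetric in $x,y$ and odd under $\varphi_3$. Near a boundary point $x=w<y$, it coincides with the alternating sum of $N$ over $\langle\varphi_1,\varphi_3\rangle$, in which $L(y,z)$ cancels too. So $h$ extends analytically there, as an odd function under $\varphi_1$.

\subsection{Uniformization by a strip}

Let $z_-<z_+$ be the roots of $tS(1,1,z)=1$. They are simple, and $z$ ranges over $[z_-,z_+]$ on $\Sigma$. Put
\[
u=e_1-e_2=(x-1)(y-1)(w-1).
\]
For fixed $z$, the equation $tS=1$ makes $e_1$ and $e_2$ non-constant affine functions of $u$. The numbers $x,y,w$ are the roots of $X^3-e_1X^2+e_2X-1$, whose discriminant is a quartic in $u$.

A double root $v$ satisfies $a(v^2+2/v)+b(2v+1/v^2)+c=1/t$, and it corresponds to $u=(v-1)^2(v^{-2}-1)$. For $z_-<z<z_+$ there is one such $v$ in each of the intervals $]0,1[$, $]-1,0[$, $]1,\infty[$ and $]-\infty,-1[$. Call $u_1,u_2,u_3,u_4$ the corresponding zeros of the discriminant. They are simple. The three roots are positive exactly when $u\in[u_3,u_1]$, and $u_4<u_3<0<u_1<u_2$. The function $u_2(z)$ is positive and analytic on the closed interval $[z_-,z_+]$.

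Set $z=\frac12(z_++z_-)+\frac12(z_+-z_-)\cos\vt$. The root $v\in\,]0,1[$, defined for $0<\vt<\pi$, extends to an analytic $2\pi$-periodic function of $\vt$. The difference $v-1$ has simple zeros on $\pi\mathbb Z$, and $v(-\vt)$ is the other positive root. Hence
\[
u_1=m(\vt)+\delta(\vt),\qquad u_3=m(\vt)-\delta(\vt),
\]
with $m$ even, $\delta$ odd, and both analytic and $2\pi$-periodic. The zeros of $\delta$ are the points of $\pi\mathbb Z$. There $\delta$ vanishes to order $3$ exactly, and $m$ to order at least $4$. We use the coordinates
\[
(\vt,\xi)\in\mathbb R\times[-1,1],\qquad u=m(\vt)+\delta(\vt)\xi,\qquad\xi=\cos\chi,\quad0\leq\chi\leq\pi.
\]
The pair $(u,z)$ is invariant under the symmetries $\iota_k(\vt,\xi)=(2k\pi-\vt,-\xi)$.

For an interval $I$, let $\mathcal O(I)$ be the space of the functions $\sqrt{1-\xi}\,g(\vt,\xi)$, with $g$ analytic on $I\times[-1,1]$. Equivalently, its elements are the series
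\[
\sum_{k\geq0}g_k(\vt)s_k,\qquad s_k=\sin\bigl((k+\tfrac12)\chi\bigr),
\]
whose coefficients are holomorphic and decay geometrically in $k$, locally uniformly near $I$. The involution $\mathcal J:s_k\mapsto(-1)^ks_k$ acts on $\mathcal O(I)$. We set $(\sigma g)(\vt)=\mathcal Jg(-\vt)$.

The side $\xi=-1$ corresponds to $x=y$, and the side $\xi=1$ to $w=\min(x,y)$. By the symmetries of $h$, the function
\[
f=h\big/\sqrt{\delta\,(u_2-u)}
\]
belongs to $\mathcal O(]0,\pi[)$.

\subsection{A boundary value problem}

\begin{lem}\label{hardy}
The function $f$ extends analytically across $\vt=0$, and $\sigma f=f$ near $\vt=0$.
\end{lem}

\begin{proof}
Let $\vt>0$ be small. We omit $z$ from the notation. Let $X(u)$ be the smallest root of the cubic for $u\in\,]u_3,u_1[$. As $u$ decreases, $X$ remains a simple root in $]0,1[$, because $1$ is a root only for $u=0$. The roots tend to $0$, $-b/a$ and $\infty$ as $u\to\infty$, so $X$ is the branch that vanishes at infinity. It is thus holomorphic on the Riemann sphere cut along $[u_1,u_2]$.

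On the cut, the boundary values $X^\pm$ are the two conjugate roots. The third root exceeds $1$, so $|X^\pm|<1$. By the maximum principle, $|X|<1$ everywhere. Since $tS(1,1,z)<1$, we may evaluate \eqref{ker} at $(X^+,X^-,z)$. This gives the boundary condition
\begin{equation}\label{bvp}
L(X^+)+L(X^-)=\Phi(X^+,X^-)\quad\text{on }[u_1,u_2].
\end{equation}

Define $D(w)=\frac12[\Phi(w,x)+\Phi(w,y)-\Phi(x,y)]$, where $x,y$ are the two other roots of the cubic having the root $w$. Their sum and product are holomorphic in $(w,z)$ near $(1,z_+)$, hence so is $D$. By construction $D$ also satisfies \eqref{bvp}, for small $u$. As $N$ vanishes at $(w,y,z)$ and $(x,w,z)$, we have
\[
h=N=2L(X(u))-2D(X(u)),\qquad u\in[u_3,u_1].
\]
Let $\omega(u)=\sqrt{(u-u_1)(u-u_2)}$, cut along $[u_1,u_2]$. The function $2(L-D)(X)/\omega$ has no jump on the cut. It is therefore holomorphic on a disc $|u|\leq\eps$, with $\eps$ independent of $\vt$.

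Write Cauchy's formula for this function on the circle $|u'|=\eps$. In the term containing $L$, push the circle to infinity. By \eqref{bvp}, this leaves an integral over $[\eps,u_2]$ in which $L$ is replaced by $\Phi(X^+,X^-)$. Now $D(X(u'))$ on the circle, $\Phi(X^+,X^-)$ on the segment, and $u_2$ are all holomorphic in $z$ at $z_+$. Parametrizing the circle and the segment by a variable $s$ in a fixed compact set, we obtain
\[
f=\int\frac{\sqrt{u_1-u}}{\sqrt\delta\,\sqrt{u'-u_1}\,(u'-u)}\,\psi(s,z)\,{\rm d}s,\qquad u'=u'(s,z).
\]
Here $u'$ is bounded away from $0$, and $\psi$ has an integrable bound. Both are holomorphic in $z$, hence even and holomorphic in $\vt$.

Let $\varrho=\sqrt{(u'-m)^2-\delta^2}$, with the determination close to $u'$, and let $r=\delta/(u'-m+\varrho)$. Then $u'=m+\frac\delta2(r+1/r)$, and the fraction in the integral equals
\[
\frac{2\sqrt{r/\delta}}{\varrho}\cdot\frac{(1+r)\sin(\chi/2)}{1-2r\cos\chi+r^2}=\frac{2\sqrt{r/\delta}}{\varrho}\sum_{k\geq0}r^ks_k.
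\]
The functions $\varrho$ and $r/\delta$ are even, holomorphic and non-zero at $\vt=0$, while $r$ is odd. The lemma follows.
\end{proof}

\subsection{Infinitely many independent branches}

We now lift $\varphi_3$ to the strip. It fixes $e_1$ and $e_2$. So it defines an analytic involution $\Theta:(\vt,\xi)\mapsto(\vt',\xi')$ of $]0,\pi[\times[-1,1]$, which preserves the two sides $\xi=\pm1$.

\begin{lem}\label{lift}
The map $\Theta$ extends analytically across $\vt=0$. For some constants $c_0>0$ and $\eta\neq0$,
\[
\pi-\vt'=c_0\vt\bigl(1+\eta\xi\vt+O(\vt^2)\bigr),\qquad\xi'=\xi+3\eta(1-\xi^2)\vt+O(\vt^2).
\]
\end{lem}

\begin{proof}
Let $e=e_1-3$. Then $S(\cdot,z_\pm)-1/t$ is a non-zero multiple of $e-k_\pm u$, where $k_\pm=a(z_\pm)/(a(z_\pm)+b(z_\pm))$. By \eqref{indep}, $k_+\neq k_-$.

Near $(e,u)=(0,0)$, the two roots $z,z'$ of $tS=1$ are analytic in $(e,u)$. They take the values $z_+$ and $z_-$ on the lines $e=k_+u$ and $e=k_-u$ respectively. So $\vt^2$ and $(\pi-\vt')^2$ are equal to $e-k_+u$ and $e-k_-u$, up to non-vanishing analytic factors. Since $u=\delta_0\xi\vt^3+O(\vt^4)$ with $\delta_0\neq0$, and $e=O(\vt^2)$, we get the first expansion. The constant $\eta$ is a non-zero multiple of $k_+-k_-$.

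Next, $\xi'=(u-m(\vt'))/\delta(\vt')$ is analytic, of the form $c_1(\xi+c_2\vt)(1-3\eta\xi\vt)+O(\vt^2)$. It equals $\pm1$ for $\xi=\pm1$. Hence $c_1=1$ and $c_2=3\eta$.
\end{proof}

Near $\vt=0$ we have $\Theta\iota_0=\iota_1\Theta$. By reflection, $\Theta$ extends to an analytic involution of the whole strip, which conjugates the translation by $2\pi$ to its inverse. The quotient of $[\delta(u_2-u)]\circ\Theta$ by $\delta(u_2-u)$ is positive, periodic and analytic. Let $J$ be its square root, and set
\[
\tau g=-J\cdot g\circ\Theta,\qquad(\mathsf Tg)(\vt)=g(\vt+2\pi).
\]
The operators $\sigma$ and $\tau$ are involutions, and each conjugates $\mathsf T$ to $\mathsf T^{-1}$. Since $h$ is odd under $\varphi_3$, we have $\tau f=f$. Using $\sigma f=f$ and $\tau f=f$ in turn, we continue $f$ to $]-\pi,\pi[$, then to $]-\pi,2\pi[$, and finally to an element of $\mathcal O(\mathbb R)$.

Let $\mathsf U=(\sigma\tau)^2\mathsf T^{-1}=\sigma\,\tau\,(\sigma\mathsf T)\,\tau$. As $\mathsf T$ commutes with $\sigma\tau$,
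\begin{equation}\label{UT}
\mathsf U^kf=\mathsf T^{-k}f,\qquad k\geq0.
\end{equation}
The operator $\mathsf U$ acts on germs at $\vt=0$, so we can compute it on Taylor series.

At $\vt=\pi$, use the local coordinate $(\pi-\vt)/c_0$. In this coordinate $\sigma\mathsf T$ has the same expression as $\sigma$. By Lemma \ref{lift}, the operator $\tau$, from germs at $\pi$ to germs at $0$, is a constant multiple of
\[
1+\eta\vt Y+O(\vt^2),\qquad Y=\xi\,\vt\partial_\vt+3(1-\xi^2)\partial_\xi+\tfrac32\xi.
\]
Here $O(\vt^2)$ is an operator that raises the order in $\vt$ by at least two. In the other direction $\tau$ is the inverse of this operator. Hence
\[
\mathsf U=1-\eta\vt\,(Y+\mathcal JY\mathcal J)+O(\vt^2).
\]
With $s_{-1}=-s_0$, the addition formulas give
\[
Y(\vt^ns_k)=\tfrac12\vt^n\bigl[(n-3k)s_{k+1}+(n+3k+3)s_{k-1}\bigr].
\]
All terms cancel in $Y+\mathcal JY\mathcal J$, except the one coming from $s_{-1}$. So if $g=\vt^n\sum_k\gamma_ks_k+O(\vt^{n+1})$, then
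\begin{equation}\label{raise}
(\mathsf U-1)g=\eta(n+3)\gamma_0\,\vt^{n+1}s_0+O(\vt^{n+2}).
\end{equation}

For small $\vt>0$ and $\xi<1$, the function $f$ is positive. Its first non-zero Taylor coefficient, say of order $n$, is thus a non-negative function of $\chi$. Since $s_0>0$ on $]0,\pi]$ and the $s_k$ are orthogonal, this coefficient has $\gamma_0>0$. By \eqref{raise}, $(\mathsf U-1)^kf$ has order exactly $n+k$. By \eqref{UT}, the translates $\mathsf T^{-k}f$ are linearly independent.

Suppose that $Q_p$ is holonomic. The functions $x,y,z\circ\varphi_3,\delta,u_2$ are algebraic in $(u,z)$, so $f$ is a holonomic function of $(u,z)$ on an open set. In the coordinates $(\vt,\xi)$, its differential equations have $2\pi$-periodic meromorphic coefficients. All the translates of $f$ satisfy them. But the solutions of these equations form a finite-dimensional space. This contradiction proves Theorem \ref{fixed}.\hfill$\square$

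\section{The holonomic models}\label{positive}

We assume here that $G$ is finite, and we prove the sufficiency in Theorem \ref{main}. On a half-line, the kernel method shows that $F$ is algebraic in all its variables, the weights included.

\subsection{Case of a Hadamard model}

We need the planar result with a free starting point and a parameter. The proof follows the method of \cite{FIM,R,DER}.

\begin{lem}\label{planar}
Let $U+\nu V$, for $\nu$ in an interval, be non-singular small-step models in the quadrant, all satisfying $(\varphi_1\varphi_2)^n={\rm id}$. Then $F$ is holonomic in $(\zeta,x,y,t,\nu)$.
\end{lem}

\begin{proof}
Take $t>0$ and $\zeta$ small and generic. The functional equation is
\[
\bigl(1-t(U+\nu V)\bigr)F=\Phi-L_1(x)-L_2(y),\qquad\Phi=\frac{\zeta_1x\,\zeta_2y}{(1-\zeta_1x)(1-\zeta_2y)},
\]
where $L_1,L_2$ are holomorphic near the closed unit disc, and $L_1(0)=0$.

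The kernel curve $E\subset\mathbb P^1\times\mathbb P^1$ has genus one. By Rouch\'e's theorem, two of the four branch points of $x$ lie in the unit disc. For $|x|=1$, one root $y$ lies inside the unit circle and the other outside. So $D_x=\{|x|\leq1\}$ is a non-separating annulus of $E$, bounded by $\Gamma=\{|x|=1,|y|<1\}$ and $\varphi_2\Gamma$. The same holds for $D_y$. The intersection $D_x\cap D_y$ is bounded by two non-separating circles, so it is an annulus.

Let $\omega_1$ be the period along $\Gamma$. Lift $D_x$ and $D_y$ to the cylinder $\mathbb C/\omega_1\mathbb Z$ so that they overlap, and lift $\varphi_2$ and $\varphi_1$ so that they preserve $D_x$ and $D_y$ respectively. Then $\varphi_1\varphi_2$ is a translation by some $\omega_3$, and $n\omega_3$ is a period of $E$. The formulas $r=L_1(x)$ on $D_x$ and $r=\Phi-L_2(y)$ on $D_y$ define a meromorphic function on the annulus $D_x\cup D_y$. On $\Gamma$ it satisfies
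\[
r\circ\varphi_1-r\circ\varphi_2=\Phi\circ\varphi_1-\Phi.
\]

The circles $\varphi_2\Gamma$ and $\varphi_1\Gamma$ are disjoint, since $|y|>1$ on the first and $|y|<1$ on the second. They bound, inside $D_x\cup D_y$, a fundamental annulus for $E'=\mathbb C/(\omega_1\mathbb Z+\omega_3\mathbb Z)$. Take two points of this annulus lying in $D_x$, with abscissas $x_0$ and $x_0'$. Let $\kappa$ be a differential on $E'$ whose only poles are these points, simple and with residues $1$ and $-1$.

We can write $\kappa$ rationally in terms of $\wp$ and $\wp'$, where $\wp$ is the Weierstrass function of $E'$. The lattices of $E$ and $E'$ are commensurable, by integer relations which are locally constant in $(t,\nu)$. By the transformation formula for $\wp$, used as in \cite[Section 6]{R}, $\kappa/{\rm d}x$ is algebraic in $(x,x_0,x_0',t,\nu)$.

Apply the residue theorem to $r\kappa$ on the fundamental annulus. It expresses $L_1(x_0)-L_1(x_0')$ as the integral of an algebraic function over $|x|=1$, plus algebraic residues at the poles of $\Phi$. This difference is thus holonomic. Continuing it to $x_0'=0$ shows that $L_1$ is holonomic. The same is true of $L_2$, and hence of $F$.
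\end{proof}

Now let $S=U+VT$ be Hadamard. We may take $T$ without constant term, and $U,V,T$ with non-negative coefficients. Split $p=(p',p'')$, where $p''$ corresponds to the variables of $T$, and split $q$ likewise. Sorting the paths by their number $k$ of steps from $VT$, as in \cite{BBKM}, gives
\[
e(p,q;n)=\sum_ke_T(p'',q'';k)\,[\nu^k]\,e_{U+\nu V}(p',q';n).
\]
One factor is a half-line model. The other is a planar model to which Lemma \ref{planar} applies; if this factor is $U+\nu V$, we take $\nu=T(z)$ with $z>0$. So $F$ is holonomic, by a Hadamard product.

\subsection{Case of a Weyl model}

Let $\Psi_p=\sum_{g\in G}\operatorname{sign}(g)\,(gx)^p$ be the orbit sum. It vanishes if some $p_i$ is zero, and $S\Psi_p=\sum_sw(s)\Psi_{p+s}$. Suppose that
\begin{equation}\label{extract}
\begin{gathered}
\text{the coordinates of every $gx$ are Laurent polynomials, and}\\
[x^q](gx)^p=0\quad\text{for $g\neq1$ and all $p,q$ in the orthant.}
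\end{gathered}
\end{equation}
Then an induction on $n$ gives
\begin{equation}\label{refl}
e(p,q;n)=[x^q]\,\Psi_pS^n.
\end{equation}
So $F$ is the positive part of a rational series, and it is holonomic.

If all the $R_i$ are monomials, $G$ acts on the exponents as a reflection group. In the Weyl case the orthant is a chamber of this group, so \eqref{extract} holds. This is the reflection principle of \cite{GZ}.

Consider a Weyl model with two right angles which is not Hadamard. By Lemma \ref{bi} we have $R_1=y$ and $R_2=x$. The planar formula \eqref{refl} remains valid, by the same induction, when $S^n$ is replaced by any product of the invariants $A_3,B_3,C_3$. So we substitute $A_3,B_3,C_3$ for the weights in the half-line series, multiply by the generating series of the planar orbit sums, and take the positive part in $x,y$. The result is $F$, which is thus holonomic.

There remain the angles $(\pi/2,\pi/3,\pi/m)$, with $m\in\{3,4,5\}$. A classification of these models is outlined in \cite{EHR}. We derive what we need from the planar classification. For groups of order $6$ and $8$, the families of Kauers and Yatchak \cite{KY} read as follows in terms of $R_1$ and $R_2$. Up to exchanging and inverting the variables,
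\begin{itemize}
\item[(I)] $R_1=cy^k$ and $R_2=c'x^l$, with $k,l\geq1$ and $kl\leq2$; or
\item[(II)] $R_2=\lambda x+\mu$ and $R_1=(\mu/\lambda^2)y^2+\gamma y+\mu^2/\lambda^2$, with $\lambda,\mu>0$.
\end{itemize}
Up to rescaling and symmetry, there are three models with a group of order $10$ \cite[Section 2.2]{EHR}; see also \cite{DR}. For them $R_1$ and $R_2$ have degree one.

At the critical point, the logarithmic derivatives of $R_1$ and $R_2$ are $-2c_{12}/c_{11}$ and $-2c_{12}/c_{22}$. They have the sign of $\cos\alpha_{12}$, and their product is $4\cos^2\alpha_{12}$. In degree one they are at most $1$ in modulus, so the angle $\pi/5$ does not occur. For an acute angle, either both variables or neither are inverted in (I) and (II). Inverting all the variables amounts to reversing the paths, which preserves the holonomy of $F$.

\begin{lem}\label{class}
Consider a Weyl model with a finite group and exactly one right angle. Either all the $R_i$ are monomials, or, up to permutation, reversal and rescaling,
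\begin{equation}\label{exc}
R_1=\beta y(z+y/z)+\gamma y+\beta^2,\qquad R_2=z(x+\beta),\qquad R_3=y.
\end{equation}
\end{lem}

\begin{proof}
Let $\alpha_{13}=\pi/2$. By \eqref{dep} and symmetry, we may assume that $R_3=R_3(y)$. We also have $R_1\circ\varphi_3=R_1$. The angle of the planar model $S(\cdot,\cdot,z)$ is continuous in $z>0$, and it takes finitely many values by Lemma \ref{order}. It is thus equal to $\alpha_{12}$. So the pair $(R_1,R_2)$ is of type (I) or (II), with coefficients rational in $z$. The same holds for $(R_2,R_3)$, with coefficients rational in $x$.

\medskip
Suppose first that $R_3=y^l$. Then $R_2$ is $z^k$ times a function of $x$, with $k,l\geq1$ and $kl\leq2$. Up to reversal there are three cases.
\begin{itemize}
\item[---] $(R_1,R_2)$ is of type (I). The coefficient of $R_1$ is a function of $z$ invariant under $z\mapsto y^l/z$. It is constant, and all the $R_i$ are monomials.
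\item[---] $R_2$ is quadratic in $x$, and $R_1=\lambda(z)y+\mu(z)$. The ratio of the extreme coefficients of $R_2$ shows that $\mu$ is constant. The invariance of $R_1$ shows that $\lambda$ is constant. This contradicts $k\geq1$.
\item[---] $R_2$ is linear in $x$. After rescaling $x$, we have $R_2=z^k(x+\beta)$ and $R_1=\beta y^2z^{-k}+\gamma(z)y+\beta^2$. With $z'=y^l/z$, the invariance of $R_1$ reads $\beta y(z^{-k}-z'^{-k})=\gamma(z')-\gamma(z)$. Parity in $y$ excludes $l=2$. For $l=1$, the left-hand side is a function of $z'$ minus a function of $z$ only if $k=1$. This gives \eqref{exc}.
\end{itemize}

Suppose now that $R_3$ is not a monomial. Up to reversal it is a polynomial. If it were quadratic, (II) would make $R_2$ free of $x$, contrary to $\alpha_{12}\neq\pi/2$. So $R_3$ is linear, and $R_2=\kappa z^2+\gamma(x)z+\kappa'$ with constants $\kappa,\kappa'>0$.

This function does not vanish at $x=0$. So $(R_1,R_2)$ is of type (II) without inversion, and $\gamma$ is a polynomial of degree $1$ or $2$. Put $q(z)=R_2(0,z)$.
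\begin{itemize}
\item[---] If $\deg\gamma=1$, then $R_1(0,z)$ is proportional to $q(z)^2/z^2$. This is impossible, as $R_1$ has degree at most $2$ in $z$.
\item[---] If $\deg\gamma=2$, then $R_1=\lambda(z)y+\mu(z)$, with $\lambda^2$ proportional to $q(z)/z^2$. Since $C_2=R_2A_2$ has small steps, $A_2$ is proportional to $1/(xz)$. Letting $y\to\infty$ in $R_1=C_1/A_1$, we find that $1/\lambda$ is a Laurent polynomial. This is impossible, as $q$ has a non-zero root.\qedhere
\end{itemize}
\end{proof}

It remains to check \eqref{extract} for the family \eqref{exc}. Set
\[
Z_1=z,\qquad Z_2=\frac yz,\qquad Z_3=\frac{x+\beta}y,\qquad Z_4=\frac{\beta(Z_1+Z_2+Z_3)+\gamma}x.
\]
The maps $\varphi_3,\varphi_2,\varphi_1$ permute these Laurent polynomials as the transpositions $(12),(23),(34)$. Hence
\[
g(x,y,z)=(Z_iZ_jZ_k-\beta,\ Z_iZ_j,\ Z_i)
\]
for a permutation $(i,j,k,l)$ of $(1,2,3,4)$. For $g\neq1$, it suffices to give $x,y,z$ non-negative degrees, not all zero, for which these three coordinates have degree at most $0$.

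If $l=1$, $2$ or $3$, take the degrees $(1,1,1)$, $(1,1,0)$ or $(1,0,0)$ respectively. Then $Z_i,Z_j,Z_k$ have degree $0$. If $l=4$, then $2$ precedes $1$ or $3$ precedes $2$. Take $(0,0,1)$ or $(0,1,0)$ respectively. Then $(Z_1,Z_2,Z_3)$ has degrees $(1,-1,0)$ or $(0,1,-1)$, and the claim follows. This completes the proof of Theorem \ref{main}.

\section{Conclusions and perspectives}

The table summarizes our results on the non-singular small-step models in the octant.

\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Group & Model & Nature of $F$ & Nature of each $Q_p$\\
\hline\hline
finite & Weyl or Hadamard & holonomic & holonomic\\
\hline
finite & Kreweras type, not Hadamard & non-holonomic & non-holonomic\\
\hline
finite & all others & non-holonomic & not treated here\\
\hline
infinite & all & non-holonomic & not treated here\\
\hline
\end{tabular}
\end{center}

We mention three questions which our arguments do not answer.
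\begin{itemize}
\item[---] Does the criterion of Theorem \ref{main} also hold for each $Q_p$, provided the walk can leave the neighborhood of the walls? Section \ref{scaling} uses a trace, and so it needs all starting points at once.
\item[---] Are the excursion series $\sum_ne(p,p;n)t^n$ of the models in Theorem \ref{fixed} non-holonomic? Our proof works at fixed $t$.
\item[---] What is the exact criterion for $d\geq4$? Theorem \ref{cone} restricts the cone, but two wedges of angle $2\pi/3$ can then interact. The method of Section \ref{krew} may apply to such models.
\end{itemize}

\end{document}
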